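\documentclass[12pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\syz}{\mathrm{Syz}}
\newcommand{\End}{\mathrm{End}}
\newtheorem{te}{Theorem}[chapter]
\newtheorem*{te*}{Theorem}
\newtheorem{p}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[te]{Definition}
\newtheorem{ex}[te]{Example}
\newtheorem{pr}[te]{Problem}
\newtheorem*{pr*}{Problem}
\newtheorem{ob}[te]{Remark}

\title{Fr\"oberg's conjecture\\ for commuting matrices of forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\chapter*{Introduction}

The Hilbert function of an ideal generated by general forms is still unknown, forty years after a formula was proposed for it. Let $f_1,\ldots,f_n$ be general forms of degrees $d_1,\ldots,d_n$ in $R:=K[X_0,\ldots,X_N]$. Fr\"oberg conjectured in \cite{Fro85} that the Hilbert series of $R/(f_1,\ldots,f_n)$ is
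\[
\Phi(z):=\left[\frac{(1-z^{d_1})\cdots(1-z^{d_n})}{(1-z)^{N+1}}\right],
\]
where the brackets delete the first non-positive coefficient and all those after it.

When the forms have no common zero, the kernel of
\[
\bigoplus_{i=1}^n\OO_{\pp^N}(-d_i)\xrightarrow{\ f_1,\ldots,f_n\ }\OO_{\pp^N}
\]
is their syzygy bundle, and for $N\ge2$ the conjecture describes its first cohomology module. The stability of this bundle for general forms of equal degree was settled by Macias Marques \cite{MM09} and by Coand\u a \cite{Coa11}. Its cohomology is the subject of the present work.

We shall allow each form to be replaced by a square matrix of forms. A \emph{commuting system of size $\rho$} is a sequence $F=(F_1,\ldots,F_n)$ of pairwise commuting $\rho\times\rho$ matrices, where the entries of $F_i$ are forms of degree $d_i$. Commutativity gives $F$ a Koszul complex, whose terms are those of $\rho$ copies of the Koszul complex of $f_1,\ldots,f_n$. Fr\"oberg's question therefore makes sense in this setting.

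\begin{pr*}
Is $\Phi(z)$ the least possible value of the Hilbert series of $R^\rho/\sum_iF_iR^\rho$, divided by $\rho$, as $F$ ranges over all commuting systems?
\end{pr*}

We shall see that the answer is affirmative for any number of variables, any number of forms and any degrees, in every characteristic. Fr\"oberg's conjecture itself asks for the minimum to be reached with $\rho=1$. We do not prove this, and the matrices we obtain are large.

\bigskip

Let us recall the earlier contributions, which concern $\rho=1$. The conjecture is clear for $n\le N+1$. It was proved for $N=1$ by Fr\"oberg \cite{Fro85} and for $N=2$ by Anick \cite{Ani86}, and for $n=N+2$ in characteristic zero it follows from a theorem of Stanley \cite{Sta80}. For forms of the same degree $d$, Hochster and Laksov \cite{HL87} verified it in degree $d+1$, and Boij, Dannetun and Lundqvist \cite{BDL26} in degree $d+2$ when $d>2$. Other ranges are treated in \cite{Aub95}, \cite{MMR03} and \cite{Nen17}. Fr\"oberg also showed that $\Phi$ is a lower bound in the lexicographic order. The assertion that it is a lower bound in each degree was named the weak Fr\"oberg conjecture by Iarrobino \cite{Iar97}.

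Several of our tools come from elsewhere. Replacing scalars by matrices in a rank problem is the idea behind non-commutative rank (see \cite{FR04}), and commuting forms with non-commutative coefficients are central in the recent proof of the Eisenbud--Green--Harris conjecture \cite{OAI26}, which deals with regular sequences. We shall build our matrices from a line bundle on a product of projective lines, in the way Eisenbud and Schreyer build Ulrich and supernatural bundles in \cite{ES03} and \cite{ES09}. We also use the standard technique of joining and smoothing rational curves (see \cite{Kol96}).

The proof runs as follows. The Koszul homology in a fixed degree gives a vector bundle on an open subset of a space of systems. We show that on suitable rational curves this bundle is a sum of copies of a single line bundle. Such a curve of systems in $N$ variables is a single system in $N+1$ variables, and for it two consecutive graded pieces of the quotient become isomorphic after taking direct sums of copies. These isomorphisms let us add one more matrix of maximal rank, and they also produce new rational curves, so that the induction can go on.

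\bigskip

The text is organised in four chapters.

In \textbf{chapter~\ref{c1}} we collect some identities for Fr\"oberg's series and describe the systems to be used.

In \textbf{chapter~\ref{c2}} we carry out the induction and obtain our main result.

\begin{te*}[\ref{main}]
Let $N,d_1,\ldots,d_n$ be positive integers. There is a commuting system $F$, of some size $\rho$, such that $R^\rho/\sum_iF_iR^\rho$ has Hilbert series $\rho\,\Phi(z)$. For every commuting system, of any size $\rho'$, this Hilbert series is at least $\rho'\,\Phi(z)$ in each degree.
\end{te*}

In \textbf{chapter~\ref{c3}} the degrees are equal. The coefficients deleted by Fr\"oberg's brackets then acquire a meaning as well, for they give all the higher Koszul homology.

\begin{te*}[\ref{natural}]
Let $N,n,d$ be positive integers, and write $(1-z^d)^n/(1-z)^{N+1}=\sum_tp(t)z^t$. Let $h(t)$ be the number of changes of sign in $p(0),\ldots,p(t)$. There is a commuting system $F$ of $n$ matrices of forms of degree $d$, of some size $\rho$, such that for all $j$ and all $t\ge0$
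\[
\dim H_j(F)_t=\begin{cases}\rho\,|p(t)|,&\text{if }j=h(t),\\0,&\text{otherwise.}\end{cases}
\]
\end{te*}

In \textbf{chapter~\ref{c4}} we return to ordinary forms. We bound from below the cohomology of every syzygy bundle and, for equal degrees, of its exterior powers. We also show that a direct sum of copies of any syzygy bundle deforms to a bundle whose first cohomology is the one predicted by Fr\"oberg.

\chapter*{Notation and conventions}

The field $K$ is algebraically closed, with no restriction on its characteristic. We fix positive integers $d_1,\ldots,d_n$, and $I,J,T$ denote subsets of $\{1,\ldots,n\}$. We write $d_T:=\sum_{i\in T}d_i$, and likewise $b_T$ for any vector $b$. The vector $(d_i)_{i\in I}$ is denoted by $\mathbf d_I$, and the unit vectors by $\mathbf e_i$.

The homology of the Koszul complex of $F$ is denoted by $H_j(F)$. A complex of vector spaces is \emph{pure of index $j$} if its homology is non-zero in homological degree $j$ and zero elsewhere. Zeros are skipped when counting changes of sign. We use freely the upper semicontinuity of the dimensions of homology and hypercohomology in families of bounded complexes.

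\chapter{Preliminaries}\label{c1}

Section~\ref{s11} contains the numerical identities we need, and section~\ref{s12} two facts about the projective line. In section~\ref{s13} we introduce a class of commuting systems parameterised by vector spaces.

\section{Fr\"oberg's series}\label{s11}

For $N\ge0$ define the integers $p_{N,I}(t)$ by
\[
\frac{\prod_{i\in I}(1-z^{d_i})}{(1-z)^{N+1}}=\sum_{t\in\mathbb Z}p_{N,I}(t)z^t.
\]
Let $\tau_{N,I}$ be the least $t\ge0$ with $p_{N,I}(t)\le0$, or $\infty$ if there is none. If $r_N(u):=\binom{u+N}{N}$ for $u\ge0$ and $r_N(u):=0$ for $u<0$, then
\[
p_{N,I}(t)=\sum_{T\subseteq I}(-1)^{|T|}r_N(t-d_T).
\]
For $i\in I$ and $J:=I\setminus\{i\}$, the generating functions give
\begin{align}
p_{N,I}(t)&=p_{N,J}(t)-p_{N,J}(t-d_i)=p_{N+1,I}(t)-p_{N+1,I}(t-1),\label{diff}\\
p_{N+1,I}(t-1)&=p_{N,J}(t-d_i)+\cdots+p_{N,J}(t-1).\label{window}
\end{align}
It follows from (\ref{diff}) that $\tau_{N,I}\le\tau_{N,J}$ and $\tau_{N,I}\le\tau_{N+1,I}$. Since $u\,r_N(u)=(N+1)\,r_{N+1}(u-1)$, we also have
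\begin{equation}\label{euler}
\sum_{T\subseteq I}(-1)^{|T|}(t-d_T)\,r_N(t-d_T)=(N+1)\,p_{N+1,I}(t-1).
\end{equation}

\section{Complexes on the projective line}\label{s12}

For $a\in\mathbb Z$ put
\[
V(a):=H^0\big(\OO_{\pp^1}(a-1)\big),\qquad\Gamma(a):=H^*\big(\OO_{\pp^1}(a-1)\big).
\]
The space $\Gamma(a)$ has dimension $|a|$. It lies in cohomological degree $0$ if $a>0$, and in degree $1$ if $a<0$.

\begin{lem}\label{binary}
Let $a<a'$ be non-zero integers of the same sign. There are $\mu,\nu\ge1$ and a $\nu\times\mu$ matrix of binary forms of degree $a'-a$ inducing an isomorphism $\Gamma(a)^\mu\to\Gamma(a')^\nu$.
\end{lem}
\begin{proof}
Suppose $a>0$ and $a'=a+1$. The $a\times(a+1)$ matrix with one variable on the diagonal and the other just above it gives an exact sequence
\[
0\longrightarrow\OO(-1)\longrightarrow\OO(a-1)^{a+1}\longrightarrow\OO(a)^a\longrightarrow0,
\]
and $\OO(-1)$ has no cohomology. For larger $a'$, take the Kronecker product of the matrices of the successive steps. For negative $a$ and $a'$, transpose and use Serre duality.
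\end{proof}

\begin{lem}\label{split}
Let $\mathcal C$ be a bounded complex of vector bundles on $\pp^1$. All its homology sheaves are direct sums of copies of $\OO(c)$ if and only if $\mathcal C(-c-1)$ has no hypercohomology.
\end{lem}
\begin{proof}
On a curve, the spectral sequence from the cohomology of the homology sheaves to the hypercohomology degenerates. The only coherent sheaves on $\pp^1$ without cohomology are the sums of copies of $\OO(-1)$.
\end{proof}

\section{Forms on a product of lines}\label{s13}

Fix an integer $m\ge1$. For $N\ge0$ consider the graded ring $A^N$ and the graded $A^N$-module $U^N$ given, for $t\ge0$, by
\[
A^N_t:=V(mt+1)^{\otimes N},\qquad U^N_t:=V\big(m(t+1)\big)\otimes\cdots\otimes V\big(m(t+N)\big),
\]
and by zero for $t<0$. For $N=0$ both are a polynomial ring in one variable. Note that $\dim U^N_t=m^NN!\,r_N(t)$.

\begin{lem}\label{free}
There is a graded homomorphism $R\to A^N$ making $U^N$ a free $R$-module generated in degree zero.
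\end{lem}
\begin{proof}
We may assume $N\ge1$. Choose $N+1$ sections of $\OO(m,\ldots,m)$ with no common zero on $(\pp^1)^N$. They define a finite morphism $\pi:(\pp^1)^N\to\pp^N$. Let $L:=\OO(m-1,2m-1,\ldots,Nm-1)$, so that $U^N_t=H^0\big((\pi_*L)(t)\big)$. By the K\"unneth formula, $(\pi_*L)(-k)$ has no cohomology for $1\le k\le N$. Hence $\pi_*L$ is a trivial bundle \cite[proposition~2.1]{ES03}.
\end{proof}

\begin{defin}
Fix also $s\ge1$, and let $W:=(K^s)^{\otimes I}$. A \emph{system of type $(N,I)$} is a collection $F=(F_i)_{i\in I}$, with $F_i\in A^N_{d_i}\otimes\End(K^s)$. We let $F_i$ act on $U^N\otimes W$ through $U^N$ and the $i$th factor of $W$.
\end{defin}

The $F_i$ commute, since $A^N$ is commutative and they use different factors of $W$. By lemma~\ref{free}, they form a commuting system over $R$ of size $\rho=m^NN!\,s^{|I|}$. We denote by $C_t(F)$ the part of degree $t$ of their Koszul complex. Its term in homological degree $j$ is
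\[
\bigoplus_{T\subseteq I,\ |T|=j}U^N_{t-d_T}\otimes W,
\]
and its Euler characteristic is $\rho\,p_{N,I}(t)$.

\begin{defin}
The degrees $u<t$ are \emph{linked} for $F$ if there are $\mu,\nu\ge1$ and a $\nu\times\mu$ matrix with entries in $A^N_{t-u}$ inducing a quasi-isomorphism $C_u(F)^\mu\to C_t(F)^\nu$.
\end{defin}

Taking Kronecker products, we see that this relation is transitive.

\begin{defin}
Let $b=(b_i)_{i\in I}$ be a vector of non-negative integers. A \emph{family of degree $b$} is a collection $F=(F_i)_{i\in I}$, with
\[
F_i\in A^N_{d_i}\otimes\End(K^s)\otimes H^0\big(\OO_{\pp^1}(b_i)\big).
\]
It gives a Koszul complex $\mathcal C_t(F)$ of vector bundles on $\pp^1$, with summands $U^N_{t-d_T}\otimes W\otimes\OO(-b_T)$. The family is \emph{balanced in degree $t$, with twist $c$}, if all homology sheaves of $\mathcal C_t(F)$ are direct sums of copies of $\OO(c)$. We say that $b$ is \emph{balanced} for $(N,I,t)$ if there is such a family for some $m$ and $s$.
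\end{defin}

Comparing the alternating sums of the degrees of the terms and of the homology sheaves, we get
\begin{equation}\label{twist}
c\,p_{N,I}(t)=-\sum_{T\subseteq I}(-1)^{|T|}b_T\,r_N(t-d_T).
\end{equation}
In particular, $b$ determines $c$ whenever $p_{N,I}(t)\ne0$. For $b=k\,\mathbf d_I$, identity (\ref{euler}) turns this into
\begin{equation}\label{slope}
(c+kt)\,p_{N,I}(t)=k(N+1)\,p_{N+1,I}(t-1).
\end{equation}

\begin{ob}\label{general}
We are free to replace $m$ and $s$ by multiples. To replace $s$ by $ks$, use the direct sum of $k$ copies of each $F_i$. To replace $m$ by $km$, pull back by a map $\varphi:\pp^1\to\pp^1$ of degree $k$ on each of the $N$ factors. Since $\varphi_*\OO(-1)\cong\OO(-1)^k$, the projection formula shows that the new module $U^N$ is a sum of $k^N$ copies of the old one, over the old ring. In both cases each complex above is replaced by a sum of copies of itself.

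For given $m$ and $s$, the systems form a vector space, and so do the families of a given degree. The vanishing of a homology group, the linking of two degrees and, by lemma~\ref{split}, being balanced with a given twist are open conditions. Therefore, if finitely many such conditions can each be satisfied, then all of them hold for a general system, or family, once $m$ and $s$ are sufficiently divisible. The word \emph{general} will always have this meaning.
\end{ob}

\chapter{Forms of arbitrary degrees}\label{c2}

Section~\ref{s21} states the property to be proved by induction and shows that balanced vectors can be added. Section~\ref{s22} passes from $N-1$ to $N$, and section~\ref{s23} from $I\setminus\{i\}$ to $I$. These steps are put together in section~\ref{s24}.

\section{Balanced families}\label{s21}

\begin{defin}
The triple $(N,I,t)$ is \emph{good} if, for a general system $F$ of type $(N,I)$, one of the following holds:
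\begin{enumerate}
\item $C_t(F)$ is exact;
\item $C_t(F)$ is pure, and a positive multiple of $\mathbf d_I$ is balanced for $(N,I,t)$.
\end{enumerate}
In the second case the index $j$ of $C_t(F)$ is called the \emph{index} of the triple. The phrase \emph{good of index at most one} will include the first case.
\end{defin}

In the first case $p_{N,I}(t)=0$, and in the second $p_{N,I}(t)$ has sign $(-1)^j$. In the second case, moreover, a general family of a balanced degree passes through a general system, so its only non-zero homology sheaf is the $j$th. If $I=\emptyset$ or $t\le0$, the triple is good, and its index, when defined, is zero.

\begin{lem}\label{sum}
If $b$ and $b'$ are balanced for $(N,I,t)$, then so is $b+b'$.
\end{lem}
\begin{proof}
Let $c$ and $c'$ be the twists. Evaluation at a point of $\pp^1$ is a surjective linear map from families to systems, and hence is open. We can thus find balanced families $F$ and $F'$, of degrees $b$ and $b'$, with the same value at a point.

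Let $X$ be the blow-up of $\pp^1\times\mathbb A^1$ at a point over $0\in\mathbb A^1$. Its fibre over $0$ is a union $X_0=D\cup D'$ of two lines meeting at a point, and line bundles on $X$ restrict to $X_0$ with every bidegree. Choose $L_i$ of bidegree $(b_i,b_i')$ and $M$ of bidegree $(-c-1,-c')$. Then $F_i$ and $F_i'$ glue to a section of $A^N_{d_i}\otimes\End(K^s)\otimes L_i$ on $X_0$. Since $H^1(X_0,L_i)=0$, it extends over a neighbourhood of $0$ in $\mathbb A^1$.

Let $\mathcal C$ be the Koszul complex in degree $t$ of the extended sections. There is an exact sequence of complexes
\[
0\longrightarrow\mathcal C_t(F')(-c'-1)\longrightarrow(\mathcal C\otimes M)|_{X_0}\longrightarrow\mathcal C_t(F)(-c-1)\longrightarrow0.
\]
By lemma~\ref{split}, the middle complex has no hypercohomology, and so the same is true on a general fibre. There $L_i$ has degree $b_i+b_i'$ and $M$ has degree $-c-c'-1$. We have obtained a balanced family of degree $b+b'$.
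\end{proof}

\section{Adding a variable}\label{s22}

\begin{p}\label{variable}
Let $N\ge1$ and $t\ge1$, and suppose that $(N-1,I,t)$ is good. Let $F$ be a general system of type $(N,I)$.
\begin{enumerate}
\item Suppose $(N-1,I,t)$ has index $j$, and let $u\in\{t-1,t\}$. Then $C_u(F)$ is pure of index $j$, exact, or pure of index $j-1$, according to whether $(-1)^jp_{N,I}(u)$ is positive, zero or negative.
\item If $p_{N-1,I}(t)=0$, or if $p_{N,I}(t-1)\,p_{N,I}(t)>0$, then $t-1$ and $t$ are linked for $F$.
\end{enumerate}
\end{p}
\begin{proof}
We go from degree $t-1$ to degree $t$ one factor at a time. For $0\le k\le N$, consider the graded $A^N$-module whose part of degree $v\ge0$ is
\[
\bigotimes_{l\le k}V\big(m(v+l)\big)\otimes\bigotimes_{l>k}V\big(m(v+l-1)\big),
\]
where $1\le l\le N$, and which is zero in negative degrees. Let $C^{(k)}$ be the part of degree $t$ of the Koszul complex of $F$ on its tensor product with $W$. Then $C^{(0)}=C_{t-1}(F)$ and $C^{(N)}=C_t(F)$.

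Fix $k\ge1$. The modules numbered $k-1$ and $k$ differ only in the $k$th factor, and the product of the other factors is $U^{N-1}_v$. If we regard the $k$th line as a line of parameters, a system of type $(N,I)$ is the same thing as a family of type $(N-1,I)$ and degree $m\,\mathbf d_I$. Let $\mathcal C$ be the complex in degree $t$ of this general family. Then
\begin{equation}\label{sections}
C^{(k-1)}=H^0\big(\mathcal C(m(t+k-1)-1)\big),\qquad C^{(k)}=H^0\big(\mathcal C(m(t+k)-1)\big).
\end{equation}
A non-zero summand of $\mathcal C$ has $d_T\le t$, so all line bundles occurring in (\ref{sections}) have degree at least $-1$. These complexes of sections therefore compute hypercohomology.

\smallskip\noindent\textsc{Case 1:} $p_{N-1,I}(t)=0$.\\
The complex $\mathcal C$ is exact at a general point, so its homology sheaves have finite support. A binary form of degree $m$ with no zero on this support induces a quasi-isomorphism $C^{(k-1)}\to C^{(k)}$. The product of these forms, for $k=1,\ldots,N$, lies in $A^N_1$ and links $t-1$ and $t$.

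\smallskip\noindent\textsc{Case 2:} $p_{N-1,I}(t)\ne0$.\\
As $m$ is sufficiently divisible, $m\,\mathbf d_I$ is balanced by lemma~\ref{sum}. Thus the only homology sheaf of $\mathcal C$ is $\OO(c)^\kappa$, in degree $j$, where $c$ and $\kappa>0$ do not depend on $k$. Put $a_k:=c+m(t+k)$. By (\ref{sections}), the homologies of $C^{(k-1)}$ and $C^{(k)}$ are $\Gamma(a_{k-1})^\kappa$ and $\Gamma(a_k)^\kappa$, compatibly with multiplication by forms on the $k$th line. Here $H^0$ lies in homological degree $j$, and $H^1$ in degree $j-1$. By (\ref{slope}) and (\ref{diff}),
\[
a_0=mN\,\frac{p_{N,I}(t-1)}{p_{N-1,I}(t)},\qquad a_N=mN\,\frac{p_{N,I}(t)}{p_{N-1,I}(t)}.
\]
This proves number~1.

If $p_{N,I}(t-1)\,p_{N,I}(t)>0$, then $a_0<\cdots<a_N$ are all non-zero and of the same sign. For each $k$, lemma~\ref{binary} gives a matrix of forms of degree $m$ on the $k$th line which induces a quasi-isomorphism from a sum of copies of $C^{(k-1)}$ to a sum of copies of $C^{(k)}$. The Kronecker product of these $N$ matrices has entries in $A^N_1$ and links $t-1$ and $t$.
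\end{proof}

\begin{co}\label{first}
Suppose that $N=0$, or that $(N-1,I,t)$ is good of index at most one for all $t\le\tau_{N,I}$.
\begin{enumerate}
\item Any two degrees $0\le u<t<\tau_{N,I}$ are linked for a general system of type $(N,I)$.
\item A general system $F$ of type $(N,I)$ has $H_0(F)_t=0$ for all $t\ge\tau_{N,I}$.
\end{enumerate}
\end{co}
\begin{proof}
Write $\tau:=\tau_{N,I}$. If $N=0$, then $\tau=\min\{d_i:i\in I\}$. For $0\le t<\tau$ the complex $C_t(F)$ is the single space $W$, and the variable links consecutive degrees. Number~2 holds because each $F_i$ is a power of the variable times an invertible matrix.

If $N\ge1$, number~1 follows from proposition~\ref{variable} by transitivity. For number~2 we may assume $\tau$ is finite. Then $p_{N-1,I}(\tau)<0$ by (\ref{diff}), so $(N-1,I,\tau)$ has index one. As $p_{N,I}(\tau)\le0$, the same proposition shows that $C_\tau(F)$ is exact or pure of index one. Hence $H_0(F)_\tau=0$, and $H_0(F)$ is generated in degree zero by lemma~\ref{free}.
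\end{proof}

\section{Adding a form}\label{s23}

In this section $i\in I$, $J:=I\setminus\{i\}$ and $u:=t-d_i$, and we assume that $(N,J,u)$ and $(N,J,t)$ are good. If $F'$ is a family of type $(N,J)$ and $F=(F',F_i)$, then $\mathcal C_t(F)$ is the mapping cone of
\begin{equation}\label{cone}
F_i:\ \mathcal C_u(F')^s(-b_i)\longrightarrow\mathcal C_t(F')^s.
\end{equation}
In the first lemma only the new matrix moves along the line. In the second all the matrices are given positive degrees, except possibly the new one.

\begin{lem}\label{same}
Suppose that $p_{N,J}(u)\,p_{N,J}(t)=0$, or that $u$ and $t$ are linked for a general system of type $(N,J)$. Then $C_t(F)$ is exact or pure for a general system $F$ of type $(N,I)$. If it is pure, a positive multiple of $\mathbf e_i$ is balanced for $(N,I,t)$.
\end{lem}
\begin{proof}
Let $F'$ be a general system of type $(N,J)$, seen as a family of degree zero. If one of $C_u(F')$ and $C_t(F')$ is exact, take $b_i=1$ and $F_i=0$. The cone of (\ref{cone}) then has at most one non-zero homology sheaf, which is a sum of copies of $\OO$ or a sum of copies of $\OO(-1)$. This proves the lemma in that case.

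Otherwise both complexes are pure of the same index $j$, with homologies $H$ and $H'$, and some matrix $G$ with entries in $A^N_{d_i}$ induces an isomorphism $H^\mu\to H'^\nu$. If $\mu=\nu$, take for $F_i$ a sum of copies of $G$, and the cone is exact.

If $\mu\ne\nu$, put $(a,a'):=(\mu,\nu)$ when $\mu<\nu$, and $(a,a'):=(-\mu,-\nu)$ when $\mu>\nu$. Let $b_i:=a'-a>0$. By lemma~\ref{binary}, some matrix $\Psi$ of binary forms of degree $b_i$ induces an isomorphism $\Gamma(a)^{\mu'}\to\Gamma(a')^{\nu'}$. Counting dimensions gives $\mu\mu'=\nu\nu'$, so $G\otimes\Psi$ is a square matrix. Take for $F_i$ a sum of copies of it. After twisting by $\OO(a'-1)$, the map (\ref{cone}) is an isomorphism on hypercohomology. By lemma~\ref{split}, the family is balanced with twist $-a'$.

Its homology sheaves are the kernel and the cokernel of
\[
H^s\otimes\OO(-b_i)\longrightarrow H'^s\otimes\OO,
\]
and both are sums of copies of $\OO(-a')$. If $a'>0$ the cokernel is zero, being globally generated. If $a'<0$ the kernel is zero, having no sections. So there is a single homology sheaf, it is locally free, and the fibre of the complex at any point is pure.
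\end{proof}

\begin{lem}\label{jump}
Suppose that $(N,J,u)$ has index $j$ and $(N,J,t)$ has index $j+1$. Let $k\ge1$ be such that $k\,\mathbf d_J$ is balanced for both, with twists $c_u$ and $c_t$, and assume $c_u\ge c_t$. Then $C_t(F)$ is pure of index $j+1$ for a general system $F$ of type $(N,I)$, and
\[
k\,\mathbf d_J+(c_u-c_t)\,\mathbf e_i
\]
is balanced for $(N,I,t)$.
\end{lem}
\begin{proof}
Take a general family $F'$ of degree $k\,\mathbf d_J$, and put $b_i:=c_u-c_t$ and $F_i:=0$. The cone of (\ref{cone}) has homology only in degree $j+1$, where it is a sum of copies of $\OO(c_t)$ and of $\OO(c_u-b_i)=\OO(c_t)$.
\end{proof}

\begin{ex}
Let $N=0$, $d_1=d_2=d_3=2$, $t=2$, $s=1$ and $J=\{1,2\}$. A general family of degree $(2,2)$ has homology $\OO$ in degree $u=0$. In degree $t$ its homology is $\OO(-4)$, the kernel of $\OO(-2)^2\to\OO$. By lemma~\ref{jump} the vector $(2,2,4)$ is balanced, and so are its permutations. Their sum $(8,8,8)$ is a multiple of $\mathbf d_I$. We recover the fact that three general binary forms of degree $8$ have syzygy bundle $\OO(-12)^2$.
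\end{ex}

\section{Main theorem}\label{s24}

The range in the next proposition goes past $\tau_{N,I}$, as far as the corresponding number for one more variable. It is this choice that closes the induction.

\begin{p}\label{induction}
For all $N\ge0$, all $I$ and all $t\le\tau_{N+1,I}$, the triple $(N,I,t)$ is good of index at most one.
\end{p}
\begin{proof}
We argue by induction on $N$ and, for each $N$, on $|I|$. We may assume that $I\ne\emptyset$ and $t\ge1$. Fix $i\in I$, and put $J:=I\setminus\{i\}$ and $u:=t-d_i$.

Since $t\le\tau_{N+1,I}\le\tau_{N+1,J}$, the triple $(N,J,v)$ is good of index at most one for every $v\le t$. The induction hypothesis also allows us to apply corollary~\ref{first} to $(N,J)$. Its second part shows that
\begin{equation}\label{negative}
p_{N,J}(v)\le0\quad\text{for }\tau_{N,J}\le v\le t.
\end{equation}
On the other hand, (\ref{window}) gives $p_{N,J}(u)+\cdots+p_{N,J}(t-1)=p_{N+1,I}(t-1)>0$. Hence $u<\tau_{N,J}$, and so $p_{N,J}(u)\ge0$. For a general system, the source of (\ref{cone}) therefore has homology only in degree zero, and the cone has homology only in degrees zero and one. There are three cases.

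\smallskip\noindent\textsc{Case 1:} $p_{N,J}(u)\,p_{N,J}(t)=0$.\\
Lemma~\ref{same} applies directly.

\smallskip\noindent\textsc{Case 2:} $p_{N,J}(u)>0$ and $p_{N,J}(t)>0$.\\
By (\ref{negative}), $0\le u<t<\tau_{N,J}$. These degrees are linked by corollary~\ref{first}, and lemma~\ref{same} applies again.

\smallskip\noindent\textsc{Case 3:} $p_{N,J}(u)>0>p_{N,J}(t)$.\\
The indices are zero and one. By lemma~\ref{sum}, some $k\,\mathbf d_J$ with $k\ge1$ is balanced in both degrees. As $t\le\tau_{N+1,J}$, we have $p_{N+1,J}(u-1)\ge0$ and $p_{N+1,J}(t-1)>0$. Formula (\ref{slope}) yields
\[
c_u+ku\ge0>c_t+kt,
\]
and therefore $c_u-c_t>kd_i$. By lemma~\ref{jump}, the general complex is pure, and the vector
\[
k\,\mathbf d_I+(c_u-c_t-kd_i)\,\mathbf e_i
\]
is balanced.

\smallskip
In every case $C_t(F)$ is exact or pure for a general system $F$ of type $(N,I)$. If it is exact, we are done. If it is pure, we have found for each $i\in I$ a balanced vector
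\[
w_i=\beta_i\,\mathbf d_I+\gamma_i\,\mathbf e_i,\qquad\beta_i\ge0,\quad\gamma_i>0.
\]
Now
\[
\sum_{i\in I}\frac{d_i}{\gamma_i}\,w_i=\Big(1+\sum_{i\in I}\frac{d_i\beta_i}{\gamma_i}\Big)\mathbf d_I.
\]
Clearing denominators and using lemma~\ref{sum}, we conclude that a positive multiple of $\mathbf d_I$ is balanced.
\end{proof}

\begin{te}\label{main}
Let $N,d_1,\ldots,d_n$ be positive integers. There is a commuting system $F$, of some size $\rho$, such that $R^\rho/\sum_iF_iR^\rho$ has Hilbert series $\rho\,\Phi(z)$. For every commuting system, of any size $\rho'$, this Hilbert series is at least $\rho'\,\Phi(z)$ in each degree.
\end{te}
\begin{proof}
Let $I:=\{1,\ldots,n\}$ and $\tau:=\tau_{N,I}$. We claim that there is a commuting system $F$ with
\begin{equation}\label{vanishing}
H_j(F)_t=0\ \text{ for }j\ge1\text{ and }t<\tau,\qquad H_0(F)_t=0\ \text{ for }t\ge\tau.
\end{equation}
If $n\le N$, a regular sequence will do. If $n\ge N+1$, then $\tau$ is finite, and we take a general system of type $(N,I)$. For $0\le t<\tau$ the triple $(N,I,t)$ is good of index at most one, by proposition~\ref{induction}, and the index is zero because $p_{N,I}(t)>0$. The second half of (\ref{vanishing}) is corollary~\ref{first}. Taking Euler characteristics in (\ref{vanishing}), we get the first statement.

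Let now $F'$ be any commuting system, of size $\rho'$. For $(\lambda_0,\lambda_1)\in K^2$, the matrices
\begin{equation}\label{pencil}
\lambda_0\,(F_i'\otimes1)+\lambda_1\,(1\otimes F_i)
\end{equation}
form a commuting system of size $\rho\rho'$. At $(0,1)$ it is a sum of copies of $F$. So, for $t<\tau$ and general $(\lambda_0,\lambda_1)$, its higher homology vanishes in degree $t$, and $H_0$ has dimension $\rho\rho'\,p_{N,I}(t)$ there. At $(1,0)$ it is a sum of $\rho$ copies of $F'$. By semicontinuity, $\dim H_0(F')_t\ge\rho'\,p_{N,I}(t)$.
\end{proof}

\chapter{Forms of the same degree}\label{c3}

Throughout this chapter all the $d_i$ are equal to $d$. We write $p_{N,n}$ and $(N,n,t)$ when $|I|=n$. The aim is to prove that every triple is good. Section~\ref{s31} supplies what is needed to apply lemmas \ref{same} and \ref{jump} to higher indices, and section~\ref{s32} contains the induction.

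\section{Signs of the coefficients}\label{s31}

The first lemma is known (see \cite{Joc18}), and we include a proof for convenience.

\begin{lem}\label{roots}
Let $n\ge N+1$ and $0\le e<d$. Then
\[
\sum_{k\ge0}p_{N,n}(e+kd)\,w^k=(1-w)^{n-N-1}g_N(w),
\]
where $g_N$ is a non-zero polynomial whose roots are all real and negative. In particular, $p_{N,n}(t-d)^2\ge p_{N,n}(t-2d)\,p_{N,n}(t)$ for all $t$.
\end{lem}
\begin{proof}
The identity holds if the coefficient of $w^k$ in $g_N$ is that of $z^{e+kd}$ in $(1+z+\cdots+z^{d-1})^{N+1}$. Thus $g_0=1$, and $g_N$ has non-negative coefficients and positive constant term. The functions
\[
\psi_N(w):=\frac{g_N(w)}{(1-w)^{N+1}}=\sum_{k\ge0}r_N(e+kd)\,w^k
\]
satisfy $N\psi_N=dw\,\psi_{N-1}'+(e+N)\psi_{N-1}$. Hence $\deg g_N\le\deg g_{N-1}+1$.

Suppose that all roots of $g_{N-1}$ are negative. The function $|w|^{(e+N)/d}\psi_{N-1}(w)$ vanishes at them and at $0$. By Rolle's theorem, $g_N$ has at least $\deg g_{N-1}$ negative roots, counted with multiplicity. The remaining root, if there is one, must be real, and therefore negative. The last assertion follows from Newton's inequalities.
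\end{proof}

\begin{lem}\label{indices}
Let $n\ge N+1$, and suppose that $(N',n,t)$ is good for all $N'\le N$ and all $t$. For $p_{N,n}(t)\ne0$, let $h_N(t)$ be the index of $(N,n,t)$. Let $u<t$ be two degrees where $p_{N,n}$ does not vanish.
\begin{enumerate}
\item We have $h_N(u)\le h_N(t)$. If equality holds, then $u$ and $t$ are linked for a general system.
\item The number $h_N(t)$ is the number of changes of sign in $p_{N,n}(0),\ldots,p_{N,n}(t)$.
\item If $t=u+d$, then $h_N(t)\le h_N(u)+1$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove number~1 by induction on $N$. For $N=0$, the complex $C_t(F)$ is the Koszul complex of $n$ commuting invertible matrices, with the terms above homological degree $\lfloor t/d\rfloor$ removed. The whole complex is exact, so $h_0(t)=\lfloor t/d\rfloor$. If two degrees have the same index, a power of the variable links them.

Let $N\ge1$. By transitivity we may assume that $p_{N,n}$ vanishes strictly between $u$ and $t$. Suppose first that $t=u+1$. If $p_{N-1,n}(t)=0$, the degrees are linked by proposition~\ref{variable}, and have the same index. Otherwise put $j:=h_{N-1}(t)$. By (\ref{diff}) we have $(-1)^jp_{N,n}(u)<(-1)^jp_{N,n}(t)$, and both assertions follow from that proposition. Suppose now that $t>u+1$. Then $p_{N-1,n}(u+1)=-p_{N,n}(u)$ and $p_{N-1,n}(t)=p_{N,n}(t)$, and the proposition gives
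\[
h_N(u)=h_{N-1}(u+1)-1<h_{N-1}(t)=h_N(t).
\]

For numbers 2 and 3, note that $0\le h_N\le n-N-1$. Indeed, a sequence of $n$ scalar forms containing $X_0^d,\ldots,X_N^d$ has no Koszul homology above degree $n-N-1$, and semicontinuity applies. By lemma~\ref{roots} and Descartes' rule, $p_{N,n}$ changes sign at least $n-N-1$ times along each residue class modulo $d$. Its sign is $(-1)^{h_N}$, and $h_N$ is non-decreasing. So $h_N$ takes each of the values $0,\ldots,n-N-1$ on each residue class, and both statements follow.
\end{proof}

\section{Main theorem}\label{s32}

\begin{p}\label{all}
For forms of the same degree, every triple $(N,n,t)$ is good.
\end{p}
\begin{proof}
We use induction on $N$ and then on $n$. For $n\le N+1$ we have $\tau_{N+1,I}=\infty$, and proposition~\ref{induction} covers all $t$. Let $n\ge N+2$, and put $u:=t-d$ and $p:=p_{N,n-1}$.

If $p(u)p(t)=0$, lemma~\ref{same} applies. By lemma~\ref{indices} it also applies if $(N,n-1,u)$ and $(N,n-1,t)$ have the same index, and the only other possibility is that their indices are $j$ and $j+1$.

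In this last case $p(u)p(t)<0$. Also $n-2\ge N+1$, since the index $j+1$ is at most $n-N-2$. Put $q:=p_{N,n-2}$, so that $p(v)=q(v)-q(v-d)$. For a family of $n-1$ matrices of degree $(kd,\ldots,kd)$, balanced in degrees $u$ and $t$, formula (\ref{twist}) reads
\[
c_v\,p(v)=kd\,(n-1)\,q(v-d),\qquad v\in\{u,t\}.
\]
Therefore
\[
c_u-c_t=kd\,(n-1)\,\frac{q(t-2d)\,q(t)-q(t-d)^2}{p(u)\,p(t)},
\]
which is non-negative by lemma~\ref{roots}. So lemma~\ref{jump} applies.

In all cases the general complex is exact or pure, and if it is pure some non-zero vector is balanced. As the degrees are equal, all permutations of this vector are balanced too. Their sum is a positive multiple of $(1,\ldots,1)$, and lemma~\ref{sum} ends the proof.
\end{proof}

\begin{te}\label{natural}
Let $N,n,d$ be positive integers, and write $(1-z^d)^n/(1-z)^{N+1}=\sum_tp(t)z^t$. Let $h(t)$ be the number of changes of sign in $p(0),\ldots,p(t)$. There is a commuting system $F$ of $n$ matrices of forms of degree $d$, of some size $\rho$, such that for all $j$ and all $t\ge0$
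\[
\dim H_j(F)_t=\begin{cases}\rho\,|p(t)|,&\text{if }j=h(t),\\0,&\text{otherwise.}\end{cases}
\]
\end{te}
\begin{proof}
If $n\le N$, take a regular sequence. Otherwise, by proposition~\ref{all} and lemma~\ref{indices}, a general system has the stated homology in the finitely many degrees $0\le t\le nd$. Its Koszul complex of sheaves on $\pp^N$ is exact, since this is an open condition and holds for scalar forms with no common zero. For $t>nd$ the terms of this complex, twisted by $\OO(t)$, have no higher cohomology. Hence $C_t(F)$ is exact, in agreement with $p(t)=0$.
\end{proof}

\begin{ex}
For five quadrics in three variables the series is
\[
1+3z+z^2-5z^3-5z^4+z^5+3z^6+z^7.
\]
Thus $H_0(F)$ lives in degrees $0$ to $2$, $H_1(F)$ in degrees $3$ and $4$, and $H_2(F)$ in degrees $5$ to $7$.
\end{ex}

\begin{ob}\label{needed}
Theorem~\ref{natural} is false in general if we ask for $\rho=1$. Let $d\ge2$ and $n\ge\dim R_d+2$. After a change of basis, $n$ general forms consist of a basis of $R_d$ and at least two zeros. In degree $2d$, the zeros give a non-zero class in $H_2$, and the kernel of $\mathrm{Sym}^2R_d\to R_{2d}$ gives non-zero classes in $H_1$.
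\end{ob}

\chapter{Cohomology and deformations of syzygy bundles}\label{c4}

We now draw consequences for ordinary forms $f_1,\ldots,f_n$. When they have no common zero, $\syz(f)$ denotes their syzygy bundle. For $N\ge2$, the presenting sequence and its exterior powers give
\begin{equation}\label{wedge}
H^1\big((\Lambda^{j+1}\syz(f))(t)\big)\cong H_j(f)_t.
\end{equation}
Section~\ref{s41} bounds these groups, section~\ref{s42} deals with deformations, and section~\ref{s43} records what remains to be done.

\section{Lower bounds}\label{s41}

Taking $\rho'=1$ in theorem~\ref{main}, we see that the Hilbert series of $R/(f_1,\ldots,f_n)$ is at least $\Phi(z)$ in each degree, as the weak Fr\"oberg conjecture asserts. For equal degrees, each of the remaining coefficients is a lower bound as well.

\begin{co}\label{bounds}
Let $f_1,\ldots,f_n$ be any forms of degree $d$ in $R$, and let $p$ and $h$ be as in theorem~\ref{natural}. Then
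\[
\dim H_{h(t)}(f)_t\ge|p(t)|\quad\text{for all }t\ge0.
\]
If $N\ge2$ and the forms have no common zero, then
\[
\dim H^1\big((\Lambda^{h(t)+1}\syz(f))(t)\big)\ge|p(t)|.
\]
\end{co}
\begin{proof}
Consider the systems (\ref{pencil}), with $F'=f$ and $F$ as in theorem~\ref{natural}. For general $(\lambda_0,\lambda_1)$, the homology in degree $t$ is concentrated in $H_{h(t)}$, and so has dimension $\rho\,|p(t)|$. Now specialise to $(1,0)$, and use (\ref{wedge}).
\end{proof}

\section{Deformations of syzygy bundles}\label{s42}

\begin{co}\label{deform}
Let $N\ge2$, and let $f_1,\ldots,f_n$ be forms of degrees $d_1,\ldots,d_n$ with no common zero. There are $\rho\ge1$ and a family of vector bundles $E_\lambda$ on $\pp^N$, parameterised by a neighbourhood of $0$ in $\mathbb A^1$, such that $E_0=\syz(f)^{\oplus\rho}$ and, for $\lambda\ne0$,
\[
\sum_t\dim H^1\big(E_\lambda(t)\big)\,z^t=\rho\,\Phi(z).
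\]
If the forms are general, of the same degree $d$, and $n\le\binom{d+N}{N}$, the bundles $E_\lambda$ can be taken semistable.
\end{co}
\begin{proof}
Let $F$ satisfy (\ref{vanishing}), and let $E_\lambda$ be the kernel of
\[
(f_i\cdot1+\lambda F_i)_i:\ \bigoplus_{i=1}^n\OO(-d_i)^\rho\longrightarrow\OO^\rho.
\]
This map is surjective for $\lambda$ near $0$, and the first cohomology module of $E_\lambda$ is $H_0(f\cdot1+\lambda F)$. Conditions (\ref{vanishing}) reduce to finitely many open conditions, which hold for $F$. So they hold for $f\cdot1+\lambda F$, except at finitely many values of $\lambda$, and we remove the non-zero ones.

Under the last hypotheses $\syz(f)$ is semistable \cite[theorem~4.1]{MM09}. So is $E_0$, and semistability is an open condition \cite{Mar76}.
\end{proof}

\section{Open questions}\label{s43}

Our proof passes to multiples of $m$ and $s$ at every step, and we have made no attempt to keep them small.

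\begin{pr}
Given $N$ and $d_1,\ldots,d_n$, for which $\rho$ is there a commuting system of size $\rho$ with Hilbert series $\rho\,\Phi(z)$?
\end{pr}

These sizes are closed under addition, and theorem~\ref{main} says that there is at least one. Fr\"oberg's conjecture is the statement that $1$ is among them.

\begin{pr}
For which $N$, $n$ and $d$ do general forms attain all the bounds in corollary~\ref{bounds}, with no further homology?
\end{pr}

Remark~\ref{needed} shows that $n$ cannot be too large with respect to $N$ and $d$.

\begin{thebibliography}{MMR03}

\bibitem[Ani86]{Ani86} D.~Anick, \emph{Thin algebras of embedding dimension three}, J. Algebra \textbf{100} (1986), 235--259.

\bibitem[Aub95]{Aub95} M.~Aubry, \emph{S\'erie de Hilbert d'une alg\`ebre de polyn\^omes quotient}, J. Algebra \textbf{176} (1995), 392--416.

\bibitem[BDL26]{BDL26} M.~Boij, E.~Dannetun and S.~Lundqvist, \emph{Independence of generic forms and the Fr\"oberg conjecture}, arXiv:2605.03872.

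\bibitem[Coa11]{Coa11} I.~Coand\u a, \emph{On the stability of syzygy bundles}, Internat. J. Math. \textbf{22} (2011), 515--534.

\bibitem[ES03]{ES03} D.~Eisenbud and F.-O.~Schreyer, \emph{Resultants and Chow forms via exterior syzygies}, with an appendix by J.~Weyman, J. Amer. Math. Soc. \textbf{16} (2003), 537--579.

\bibitem[ES09]{ES09} D.~Eisenbud and F.-O.~Schreyer, \emph{Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. \textbf{22} (2009), 859--888.

\bibitem[FR04]{FR04} M.~Fortin and C.~Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. \textbf{52} (2004), B52f.

\bibitem[Fr\"o85]{Fro85} R.~Fr\"oberg, \emph{An inequality for Hilbert series of graded algebras}, Math. Scand. \textbf{56} (1985), 117--144.

\bibitem[HL87]{HL87} M.~Hochster and D.~Laksov, \emph{The linear syzygies of generic forms}, Comm. Algebra \textbf{15} (1987), 227--239.

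\bibitem[Iar97]{Iar97} A.~Iarrobino, \emph{Inverse system of a symbolic power III: thin algebras and fat points}, Compositio Math. \textbf{108} (1997), 319--356.

\bibitem[Joc18]{Joc18} K.~Jochemko, \emph{On the real-rootedness of the Veronese construction for rational formal power series}, Int. Math. Res. Not. (2018), 4780--4798.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[MM09]{MM09} P.~Macias Marques, \emph{Stability and moduli spaces of syzygy bundles}, doctoral thesis, Universitat de Barcelona, 2009.

\bibitem[Mar76]{Mar76} M.~Maruyama, \emph{Openness of a family of torsion free sheaves}, J. Math. Kyoto Univ. \textbf{16} (1976), 627--637.

\bibitem[MMR03]{MMR03} J.~Migliore and R.~M.~Mir\'o-Roig, \emph{Ideals of general forms and the ubiquity of the weak Lefschetz property}, J. Pure Appl. Algebra \textbf{182} (2003), 79--107.

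\bibitem[Nen17]{Nen17} G.~Nenashev, \emph{A note on Fr\"oberg's conjecture for forms of equal degrees}, C. R. Math. Acad. Sci. Paris \textbf{355} (2017), 272--276.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Commuting division-coefficient forms and the Artinian Eisenbud--Green--Harris conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[Sta80]{Sta80} R.~Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980), 168--184.

\end{thebibliography}

\end{document}
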